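# Typical representations: all depth-zero blocks of reductive p-adic groups, and all blocks of GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the typical representations of every maximal compact subgroup, for every depth-zero Bernstein block of every connected reductive $p$-adic group, with no hypothesis on the residue field. In arbitrary depth, we classify the typical representations for every block of $\mathrm{GL}_n(F)$ when $q>3$. We also classify them for the principal series blocks of split groups when $q>5$ and Roche's types are available.

## 1. Introduction

Let $F$ be a non-archimedean local field with ring of integers $\mathfrak o$ and residue field of cardinality $q$ and characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive group. All representations are smooth and complex.

Let $\mathfrak s=[M,\sigma]$ be an inertial class of $G$. An irreducible representation $\tau$ of a compact open subgroup $K$ is **$\mathfrak s$-typical** if every irreducible representation of $G$ containing $\tau$ has inertial support $\mathfrak s$. If $(J,\lambda)$ is an $\mathfrak s$-type and $J\subset K$, then every irreducible constituent of $\operatorname{Ind}_J^K\lambda$ is $\mathfrak s$-typical. The problem is to decide whether there are any others.

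### Previous results

- Henniart [H] treated all blocks of $\mathrm{GL}_2$. Paškūnas [P] treated the supercuspidal blocks of $\mathrm{GL}_n$.
- Nadimpalli treated the depth-zero blocks of $\mathrm{GL}_n$ in [N1]. In [N2] he treated $M=\mathrm{GL}_{n-1}\times \mathrm{GL}_1$ for $q>2$, the principal series for $q>3$, and all blocks of $\mathrm{GL}_3$ for $q>2$. He records the general case of $\mathrm{GL}_n$ as open.
- Latham [L1] treated the depth-zero *supercuspidal* blocks of arbitrary $G$. Latham and Nevins [LN] have partial results for tame supercuspidal blocks. The preprint [L2] studies those typical representations that contain a Kim–Yu type.
- Mondal and Nadimpalli [MN, Theorem 1.1] treated non-supercuspidal depth-zero blocks under four hypotheses: $G$ is split symplectic or special orthogonal, $q>5$, $K$ is hyperspecial, and $\sigma$ comes from a hyperspecial subgroup of $M$ contained in $K$. For the same $G$, $q$ and $K$, their Theorem 1.2 treats the principal series blocks $[T,\chi_1\boxtimes\dots\boxtimes\chi_n]$ in which the $\chi_i$ have pairwise distinct conductors.

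### New results

Let $\mathcal B$ be the extended Bruhat–Tits building of $G$. For a point or facet $C$, let $G_C\supset G_C^\circ\supset G_C^+$ be its pointwise stabiliser, its parahoric subgroup, and the pro-unipotent radical of the latter. Put $\mathsf G_C=G_C^\circ/G_C^+$. Every maximal compact subgroup of $G$ equals $G_x$ for some point $x$.

A **depth-zero type** is a pair $(G_C,\lambda)$, where $C$ is a facet and $\lambda$ is an irreducible representation of $G_C/G_C^+$ whose restriction to $\mathsf G_C$ is cuspidal.

Our first theorem removes all four hypotheses from [MN, Theorem 1.1].

**Theorem A.** *Let $G$ and $F$ be arbitrary. Let $x\in\mathcal B$, $K=G_x$ and $K^+=G_x^+$. Let $\mathfrak s=[M,\sigma]$ have depth zero, and let $P$ be a parabolic subgroup with Levi factor $M$. For an irreducible representation $\tau$ of $K$, the following are equivalent.*

1. *$\tau$ is $\mathfrak s$-typical.*
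2. *$\tau$ occurs in $(i_P^G\sigma)^{K^+}$.*
3. *$\tau$ occurs in $\operatorname{Ind}_{G_C}^K\lambda$ for some depth-zero $\mathfrak s$-type $(G_C,\lambda)$ with $x\in\overline C$.*

If $x$ is special and lies in an apartment of $M$, the space in (2) is $\operatorname{Ind}_{(K\cap P)K^+}^K\sigma^{K^+\cap M}$. In the setting of [MN] this is their $\operatorname{ind}_{P(1)}^K\tau_M$.

The next two theorems hold in arbitrary depth.

**Theorem B.** *Let $G=\mathrm{GL}_n(F)$ with $q>3$, and let $\mathfrak s=[M,\sigma]$ be any inertial class. Let $(J,\lambda)$ be a $G$-cover of a maximal simple type in $\sigma$, for example the Bushnell–Kutzko type [BK2]. Let $K\supset J$ be a maximal compact subgroup. Then the $\mathfrak s$-typical representations of $K$ are exactly the irreducible constituents of $\operatorname{Ind}_J^K\lambda$. Each has the same multiplicity in $\operatorname{Ind}_J^K\lambda$ as in $i_P^G\sigma$.*

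This gives the uniqueness in the inertial local Langlands correspondence conjectured by Emerton and Gee (Corollary 5.4). Theorem B is false for $q=2$, by [H]. For $q=3$ we prove it only under an extra condition (Remark 5.3).

Now let $G$ be split, with maximal split torus $T$ and Weyl group $W$. Let $T_0$ be the maximal compact subgroup of $T$, and let $I$ be the Iwahori subgroup of an alcove $C_0$ in the apartment of $T$. Roche attaches to each character $\chi$ of $T$ a pair $(J_\chi,\rho_\chi)$ with $T_0\subset J_\chi\subset I$. Under his hypotheses, which exclude some small $p$, it is a $G$-cover of $(T_0,\chi|_{T_0})$ [R, §7].

**Theorem C.** *Let $G$ be split, let $q>5$, and assume that Roche's pairs are covers. Let $\chi$ be any character of $T$, and let $K=G_x$ with $x\in\overline{C_0}$. Then the $[T,\chi]$-typical representations of $K$ are exactly the irreducible constituents of the representations $\operatorname{Ind}_{J_{w\chi}}^K\rho_{w\chi}$, $w\in W$. If $x$ is special, $w=1$ suffices.*

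This extends [MN, Theorem 1.2] to all split groups and all maximal compact subgroups, and removes the condition on conductors.

### Methods and credit

Theorem A follows from a dimension count in finite reductive groups, applied along a gallery in $\mathcal B$. Theorems B and C use the coprime action of a finite central subgroup of $M$ on pro-$p$ subgroups of $K$.

Three ideas are borrowed. Observation (3.1) is the mechanism of [P], [L1] and [MN, Lemma 4.1]. Detecting atypical representations by twisting with tame characters goes back to [H], [N2] and [MN]. The representations $\xi_\theta$ in §6 are instances of the induction functor of [CMO].

## 2. Notation and standard facts

For subgroups $H,X$ of $G$ we write $H_X=H\cap X$. If $H$ is compact, $e_H$ denotes averaging over $H$, and $V[\eta]$ is the isotypic subspace of $V$ for an irreducible representation $\eta$ of $H$. Haar measures on compact groups have mass one. Opposite parabolic subgroups are written $P=MU$ and $\bar P=M\bar U$. The maximal split central torus of $M$ is $A_M$, and we put $d([M,\sigma])=\dim A_M$.

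### 2.1. Bernstein components

Say that an irreducible representation $\tau$ of a compact open subgroup $K$ **meets** $\mathfrak s$ if it occurs in an irreducible representation with inertial support $\mathfrak s$.

The compactly induced representation $\operatorname{ind}_K^G\tau$ is finitely generated, so each of its nonzero Bernstein components has an irreducible quotient. Hence $\tau$ meets $\mathfrak s$ if and only if the $\mathfrak s$-component of $\operatorname{ind}_K^G\tau$ is nonzero. In particular, $\tau$ meets at least one class.

Also, $\tau$ meets $[M,\sigma]$ if and only if it occurs in $i_P^G\sigma$. Indeed, by Mackey's formula, an unramified twist of $\sigma$ does not change $(i_P^G\sigma)|_K$.

### 2.2. Covers

We use the definition of [BK1] in the equivalent form given in [KY, 4.2]. A pair $(J,\lambda)$ is a **$G$-cover** of $(J_M,\lambda_M)$ if $\lambda|_{J_M}=\lambda_M$ and, for every parabolic subgroup $P=MU$ with Levi factor $M$:

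- $J=J_{\bar U}J_MJ_U$, and $\lambda$ is trivial on $J_U$ and $J_{\bar U}$;
- for every representation $V$ of $G$, the map from $V[\lambda]$ to the Jacquet module $V_U$ is injective.

The image of this map is then $V_U[\lambda_M]$ [BK1, 7.9]. A cover of a type is a type for the corresponding inertial class [BK1, 8.3]. If $L\supset M$ is a Levi subgroup, then $(J,\lambda)$ covers $(J_M,\lambda_M)$ if and only if it covers $(J_L,\lambda|_{J_L})$ and the latter is an $L$-cover of $(J_M,\lambda_M)$ [BK1, 8.5].

Suppose $J$ lies in a compact open subgroup $K$, and let $V$ be a representation of $K$. Then

$$e_{K_U}\ \text{is injective on}\ V[\lambda].\tag{2.1}$$

Indeed, $V$ embeds in $\operatorname{ind}_K^GV$, and a vector killed by $e_{K_U}$ maps to zero in the Jacquet module.

### 2.3. The building

Let $D$ be a facet. If $D\subset\overline C$, then $G_D^+\subset G_C^+\subset G_C^\circ\subset G_D^\circ$. The map
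$$C\longmapsto \mathsf P_{D,C}:=G_C^\circ/G_D^+$$
is a bijection from such facets $C$ onto the parabolic subgroups of $\mathsf G_D$. The unipotent radical of $\mathsf P_{D,C}$ is $G_C^+/G_D^+$. Maximal proper parabolic subgroups correspond to facets with $\dim C=\dim D+1$. See [T, §3] and [MP].

**Lemma 2.1.** *Let $x\in\mathcal B$ and $z\in D$. Let $C$ be the facet containing the points of the segment $(z,x]$ close to $z$, with $C=D$ if $x=z$. Then the image of $G_x\cap G_D^\circ$ in $\mathsf G_D$ is $\mathsf P_{D,C}$.*

*Proof.* An element of $G_x\cap G_D^\circ$ fixes $[z,x]$, so it stabilises $C$. Its image therefore normalises $\mathsf P_{D,C}$, and so lies in it.

Conversely, take an apartment containing $z$ and $x$. The group $\mathsf P_{D,C}$ is generated by the images of the parahoric subgroup of the corresponding minimal Levi subgroup and of the affine root groups $U_\psi$ with $\psi(z)=0$ and $\psi|_C\ge0$. Such $\psi$ satisfy $\psi(x)\geq 0$, so all these groups fix $x$. ∎

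### 2.4. Depth-zero types

We use two results of Moy–Prasad [MP, §§5–6] and Morris [Mo, §4].

- An irreducible representation has depth-zero inertial support if and only if it has a nonzero $G_C^+$-fixed vector for some facet $C$.
- A depth-zero type $(G_C,\lambda)$ is a type for a single depth-zero inertial class $\mathfrak s$, and $d(\mathfrak s)=\dim C$.

## 3. Depth zero

### 3.1. A lemma on finite reductive groups

Let $\mathsf G$ be the group of rational points of a connected reductive group over a finite field. Call a representation of $\mathsf G$, possibly reducible or zero, *cuspidal* if it has no nonzero vector fixed by the unipotent radical of a proper parabolic subgroup.

Let $\mathsf P$ be a proper parabolic subgroup, and let $V\neq0$ be any representation of $\mathsf P$. We do not assume that the unipotent radical acts trivially on $V$. Then

$$\operatorname{Ind}_{\mathsf P}^{\mathsf G}V\ \text{is not cuspidal}.\tag{3.1}$$

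Indeed, an opposite unipotent radical $\bar{\mathsf U}$ meets $\mathsf P$ trivially, so the restriction to $\bar{\mathsf U}$ contains the regular representation.

**Lemma 3.1.** *Let $\mathsf P$ be a maximal proper parabolic subgroup with unipotent radical $\mathsf U$. Let $V$ be a finite-dimensional representation of $\mathsf P$, and put $X=\operatorname{Ind}_{\mathsf P}^{\mathsf G}V$. Assume that:*

*(a) $X$ has no irreducible cuspidal constituent;*

*(b) for every maximal proper parabolic subgroup $\mathsf Q$, with unipotent radical $\mathsf N$, the representation $X^{\mathsf N}$ of $\mathsf Q/\mathsf N$ is cuspidal.*

*Then $\mathsf U$ acts trivially on $V$.*

*Proof.* The hypotheses pass to direct summands of $V$. So we may suppose that $V^{\mathsf U}=0$ and $V\ne0$, and seek a contradiction.

Write $X=\bigoplus V_{\mathsf P'}$, where $\mathsf P'$ runs over the conjugates of $\mathsf P$ and $V_{\mathsf P'}$ is the corresponding translate of $V$. For $\mathsf Q$ as in (b), Mackey's formula gives

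$$X^{\mathsf N}\cong\bigoplus_{\mathsf P'}\operatorname{Ind}_{(\mathsf P'\cap\mathsf Q)\mathsf N/\mathsf N}^{\mathsf Q/\mathsf N}\big(V_{\mathsf P'}\big)^{\mathsf P'\cap\mathsf N},\tag{3.2}$$

where $\mathsf P'$ is now taken up to $\mathsf Q$-conjugacy.

Each inducing subgroup in (3.2) is parabolic in $\mathsf Q/\mathsf N$. By (b) and (3.1), a term can be nonzero only if this subgroup is all of $\mathsf Q/\mathsf N$. In that case $\mathsf P'$ contains a Levi factor of $\mathsf Q$. As $\mathsf Q$ is maximal, either $\mathsf P'=\mathsf Q$ or $\mathsf P'$ is opposite to $\mathsf Q$.

The term $\mathsf P'=\mathsf Q$ vanishes because $V^{\mathsf U}=0$. The parabolic subgroups opposite to $\mathsf Q$ form one $\mathsf Q$-orbit, and they meet $\mathsf N$ trivially. Fixing $\bar{\mathsf P}$ opposite to $\mathsf P$, we obtain

$$\dim X^{\mathsf N}=\begin{cases}\dim V&\text{if }\mathsf Q\text{ is conjugate to }\bar{\mathsf P},\\0&\text{otherwise.}\end{cases}\tag{3.3}$$

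By (a) and (3.3), every irreducible constituent of $X$ has a nonzero $\bar{\mathsf U}$-fixed vector. Put $Y=X^{\bar{\mathsf U}}$. The natural map $\operatorname{Ind}_{\bar{\mathsf P}}^{\mathsf G}Y\to X$ is then surjective. It is an isomorphism, since $\dim Y=\dim V$ and $|\bar{\mathsf P}|=|\mathsf P|$.

Now compute $X^{\mathsf U}$ by applying Mackey's formula to $\operatorname{Ind}_{\bar{\mathsf P}}^{\mathsf G}Y$, with $\mathsf Q=\mathsf P$. The term indexed by $\bar{\mathsf P}$ has dimension $\dim Y$, so $X^{\mathsf U}\neq0$. By (3.3), $\mathsf P$ is conjugate to $\bar{\mathsf P}$. There is thus a second term, indexed by $\mathsf P$ itself. It also has dimension $\dim Y$, because $\bar{\mathsf U}$ acts trivially on $Y$. Hence $\dim X^{\mathsf U}\ge2\dim V$, contradicting (3.3). ∎

### 3.2. Walking towards $x$

**Proposition 3.2.** *Let $\tau$ be an irreducible representation of $K=G_x$ which meets a depth-zero class and is nontrivial on $K^+$. Then $\tau$ meets two depth-zero classes $\mathfrak s_1,\mathfrak s_2$ with $d(\mathfrak s_2)=d(\mathfrak s_1)-1$.*

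*Proof.* Put $\Pi=\operatorname{ind}_K^G\tau$. For a facet $D$, let $\mathsf P_D$ be the image of $K\cap G_D^\circ$ in $\mathsf G_D$, and put
$$V_D=\tau^{K\cap G_D^+},\qquad X_D=\operatorname{Ind}_{\mathsf P_D}^{\mathsf G_D}V_D .$$
By Mackey's formula, $X_D$ embeds in $\Pi^{G_D^+}$. Moreover, $\Pi^{G_D^+}\ne0$ if and only if $V_{gD}\neq0$ for some $g\in G$.

If $\Pi^{G_D^+}$ has an irreducible cuspidal constituent, then $\Pi$ contains a depth-zero type $(G_D,\lambda)$. By §2.1 and §2.4, $\tau$ then meets a depth-zero class $\mathfrak s$ with $d(\mathfrak s)=\dim D$.

By hypothesis $\Pi$ has an irreducible quotient of depth zero, so $\Pi^{G_C^+}\neq0$ for some facet $C$. Let $d$ be the largest dimension of such a facet. By §2.3,

$$\Pi^{G_C^+}\ \text{is cuspidal for every facet }C\text{ of dimension }d.\tag{3.4}$$

So $\tau$ meets a depth-zero class $\mathfrak s_1$ with $d(\mathfrak s_1)=d$. Suppose it meets no depth-zero class $\mathfrak s_2$ with $d(\mathfrak s_2)=d-1$. Then

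$$\Pi^{G_D^+}\ \text{has no irreducible cuspidal constituent when }\dim D=d-1.\tag{3.5}$$

We show that $\tau^{K^+}\ne0$. This is a contradiction, since $K^+$ is normal in $K$.

*Step 1.* Choose a facet $C$ of dimension $d$ with $V_C\neq0$, and an apartment containing $C$ and $x$. Let $\mathcal E$ be the affine span of $C$ in this apartment.

The representation $X_C$ is nonzero and cuspidal, and $\mathsf P_C$ is parabolic by Lemma 2.1. So $\mathsf P_C=\mathsf G_C$ by (3.1). By Lemma 2.1 again, a segment from a point of $C$ to $x$ starts inside $C$. Hence $x\in\mathcal E$.

*Step 2.* The space $\mathcal E$ is a union of facets. Those of dimension $d$ are the chambers of the locally finite hyperplane arrangement cut out on $\mathcal E$ by the walls not containing $\mathcal E$. Among the chambers $C\subset\mathcal E$ with $V_C\neq0$, choose one that is strictly separated from $x$ by the fewest hyperplanes. We claim that $x\in\overline C$.

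Otherwise, $C$ has a face $D$ of dimension $d-1$ whose span strictly separates $C$ from $x$. Let $C'\subset\mathcal E$ be the chamber on the other side of $D$. A segment from a point of $D$ to $x$ immediately enters $C'$. So $\mathsf P_D=\mathsf P_{D,C'}$, which is a maximal proper parabolic subgroup of $\mathsf G_D$.

We apply Lemma 3.1 to $X_D$. Hypothesis (a) follows from (3.5). For (b), write $\mathsf Q=\mathsf P_{D,C''}$ with $\dim C''=d$. Then $X_D^{\mathsf N}\subset\Pi^{G_{C''}^+}$, which is cuspidal by (3.4).

So $G_{C'}^+/G_D^+$ acts trivially on $V_D$. Since $G_D^+\subset G_C^+$, we get
$$V_{C'}=V_D\supset V_C\neq0 .$$
But $C'$ is strictly separated from $x$ by one hyperplane fewer than $C$. This contradicts the choice of $C$ and proves the claim.

Since $x\in\overline C$, we have $K^+\subset K\cap G_C^+$. Therefore $\tau^{K^+}\supset V_C\neq0$. ∎

### 3.3. Proof of Theorem A

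(1)⇒(2). An $\mathfrak s$-typical $\tau$ meets $\mathfrak s$ and no other class. So it occurs in $i_P^G\sigma$ by §2.1, and it is trivial on $K^+$ by Proposition 3.2.

(2)⇒(3). Among the facets $C$ with $x\in\overline C$ and $\tau^{G_C^+}\ne0$, choose one of largest dimension. Then $G_C\subset K$, and $\tau^{G_C^+}$ is a representation of $G_C$ whose restriction to $\mathsf G_C$ is cuspidal. So $\tau$ contains a depth-zero type $(G_C,\lambda)$. Since $\tau$ meets $\mathfrak s$, this is an $\mathfrak s$-type.

(3)⇒(1). This is Frobenius reciprocity. ∎

**Corollary 3.3.** *Let $J$ be any compact open subgroup, and let $\rho$ be a representation of $J$ that is typical for a depth-zero class. For every point $x$ fixed by $J$, the group $J$ contains $G_x^+$ and $\rho$ is trivial on $G_x^+$.*

*Proof.* Every constituent of $\operatorname{Ind}_J^{G_x}\rho$ is typical. So $G_x^+$ lies in the kernel of this induced representation, which is contained in $\ker\rho$. ∎

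## 4. A finite central subgroup of $M$

From now on $\mathfrak s=[M,\sigma]$ has arbitrary depth, and $K=G_x$ with $x$ in an apartment of $M$. Then $K\cap Q=K_LK_N$ for every parabolic subgroup $Q=LN$ with $L\supset M$.

Let $\boldsymbol\mu\subset F^\times$ be the group of $(q-1)$-th roots of unity, and put
$$A=X_*(A_M)\otimes\boldsymbol\mu\subset K .$$
This is a finite central subgroup of $M$ of order prime to $p$. The *weights* of a representation of $A$ are the characters of $A$ occurring in it. Let $\omega$ be the character by which $A$ acts on $\sigma$, and let $\Omega$ be its orbit under $N_G(M)$. For a Levi subgroup $L\supset M$, let $\Phi_L$ be the set of roots of $A_M$ in $L$.

**Lemma 4.1.** *Let $\tau$ be an $\mathfrak s$-typical representation of $K$, and let $P=MU$ be any parabolic subgroup with Levi factor $M$. If an irreducible representation $\sigma'$ of $M$ satisfies $\operatorname{Hom}_{K_M}(\tau^{K_U},\sigma')\neq0$, then $\sigma'$ is supercuspidal and $[M,\sigma']=\mathfrak s$. All weights of $A$ on $\tau^{K_U}$ lie in $\Omega$.*

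*Proof.* By Frobenius reciprocity, $\tau$ occurs in $\operatorname{Ind}_{K\cap P}^K\sigma'\subset i_P^G\sigma'$. So it occurs in an irreducible subquotient of $i_P^G\sigma'$. The cuspidal support of $\sigma'$ therefore represents $\mathfrak s$, which gives the first statement.

Every irreducible constituent of $\tau^{K_U}$ occurs in some irreducible $\sigma'$, by §2.1 applied to $M$. Comparing central characters gives the second statement. ∎

We use two standard facts about a subgroup $A'\subset A$.

**(F1)** Let $H$ be a closed pro-$p$ subgroup normalised by $A$, and let $H'$ be an $A$-stable open normal subgroup of $H$. Then the map of centralisers $C_H(A')\to C_{H/H'}(A')$ is surjective. This holds because $|A'|$ is prime to $p$.

**(F2)** Over a splitting field, $U$ is a product of root groups on which $A$ acts by scalars. Hence an element of $C_U(A')$ involves only roots that are trivial on $A'$.

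## 5. A trace identity, and $\mathrm{GL}_n$

**Lemma 5.1.** *Let $H\subset K$ be a closed pro-$p$ subgroup normalised by $A$. Let $\eta$ be an irreducible representation of $H$ with $\eta(aha^{-1})=\eta(h)$ for all $a\in A$ and $h\in H$. For every finite-dimensional representation $V$ of $AH$ and every $a\in A$,*
$$\operatorname{tr}\big(a\mid V[\eta]\big)=\dim\eta\int_{C_H(a)}\operatorname{tr}(ac\mid V)\,\overline{\operatorname{tr}\eta(c)}\,dc .$$

*Proof.* Put $\phi(ah)=\operatorname{tr}(ah\mid V)\,\overline{\operatorname{tr}\eta(h)}$. This is a class function on $AH=A\ltimes H$, because $ah\mapsto\eta(h)$ is a representation. The left side equals $\dim\eta\int_H\phi(ah)\,dh$.

By (F1) we may assume that $H$ is finite. Let $R$ be a set of representatives for $H/C_H(a)$, and consider the map
$$R\times C_H(a)\to aH,\qquad (h,c)\mapsto h\,ac\,h^{-1}.$$
The prime-to-$p$ part of $hach^{-1}$ is $hah^{-1}$, which determines $h\in R$. So the map is injective, and it is bijective by counting. The formula follows. ∎

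### 5.1. Descent to the Levi subgroup

Say that a cover $(J,\lambda)$ of $(J_M,\lambda_M)$ has a **pro-$p$ core** $(H,\eta)$ if:

- $H$ is an open normal pro-$p$ subgroup of $J$, and $J=J_MH$;
- $\lambda|_H$ is a multiple of the irreducible representation $\eta$;
- $(H,\eta)$ is a cover of $(H_M,\eta|_{H_M})$.

In this case $J_U=H_U$ and $J_{\bar U}=H_{\bar U}$.

Call $a\in A$ **isolated in $L$** if the roots in $\Phi_L$ that are trivial on $a$ span $\mathbb Q\Phi_L$. Consider the following condition on $\mathfrak s$.

> **(R)** For every Levi subgroup $L\supsetneq M$, there is no nonzero finite-dimensional representation of $A$ whose weights lie in $\Omega$ and whose character is supported on the elements isolated in $L$.

**Proposition 5.2.** *Assume (R). Let $(J,\lambda)$ be a cover of $(J_M,\lambda_M)$ with a pro-$p$ core, such that $A\subset J\subset K$. For every $\mathfrak s$-typical representation $\tau$ of $K$ and every $P=MU$,*
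$$\operatorname{Hom}_J(\lambda,\tau)\cong\operatorname{Hom}_{J_M}(\lambda_M,\tau^{K_U}).$$

*Proof.* Let $(H,\eta)$ be the core, and write $\eta_L=\eta|_{H_L}$. By the Iwahori decomposition, $\eta(aha^{-1})=\eta(h)$ for $a\in A$ and $h\in H$.

For a parabolic subgroup $Q=LN$ with $L\supset M$, define the $A$-module
$$X_Q=\tau^{K_N}[\eta_L].$$
Suppose $P=MU\subset Q$. Then $K_U=K_{U\cap L}K_N$, and $(H_L,\eta_L)$ is an $L$-cover of $(H_M,\eta_M)$. By (2.1) applied in $L$, the $A$-equivariant map
$$e_{K_U}\colon X_Q\to X_P$$
is injective. We prove that it is bijective for all pairs $P\subset Q$, by induction on $\dim L$. The case $L=M$ is trivial.

Let $L\supsetneq M$, and let $a\in A$ be an element that is not isolated in $L$. Let $L'$ be the Levi subgroup between $M$ and $L$ whose roots are the elements of $\Phi_L$ in the rational span of $\{\alpha\in\Phi_L:\alpha(a)=1\}$. Then $L'\neq L$. Choose a parabolic subgroup $Q'=L'N'\subset Q$, and put $P'=(P\cap L')N'=MU'$.

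Consider the following four pro-$p$ subgroups of $K_L$:
$$H_L,\qquad H_{L'}K_{N'\cap L},\qquad H_MK_{U\cap L},\qquad H_MK_{U'\cap L}.$$
Equip them with $\eta_L,\eta_{L'},\eta_M,\eta_M$ respectively, extended trivially over the unipotent factors. The corresponding isotypic subspaces of $\tau^{K_N}$ are $X_Q$, $X_{Q'}$, $X_P$ and $X_{P'}$.

By (F2) and the uniqueness of Iwahori decompositions, the centraliser of $a$ in each of the four groups lies in $L'$. In the first two groups it is therefore $C_{H_{L'}}(a)$. In the last two it is $H_M\,C_{K_{U\cap L'}}(a)$, because $U'\cap L'=U\cap L'$. Lemma 5.1 now gives
$$\operatorname{tr}(a\mid X_Q)=\operatorname{tr}(a\mid X_{Q'}),\qquad \operatorname{tr}(a\mid X_P)=\operatorname{tr}(a\mid X_{P'}).$$
By induction, $X_{Q'}\cong X_{P'}$ as $A$-modules. So $a$ has trace zero on $X_P/e_{K_U}X_Q$.

The character of this quotient is thus supported on the elements isolated in $L$. Its weights lie in $\Omega$ by Lemma 4.1. By (R) it is zero, which completes the induction.

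Taking $Q=G$, we get a $J_M$-equivariant isomorphism $e_{K_U}\colon\tau[\eta]\to\tau^{K_U}[\eta_M]$. The groups $J_U$ and $J_{\bar U}$ act trivially on both $\lambda$ and $\tau[\eta]$. Hence
$$\operatorname{Hom}_J(\lambda,\tau)=\operatorname{Hom}_{J_M}(\lambda_M,\tau[\eta])\cong\operatorname{Hom}_{J_M}(\lambda_M,\tau^{K_U}).\qquad∎$$

Condition (R) holds in any group once $q$ is large. To see this, choose a cocharacter $\nu$ of $A_M$ with $\langle\alpha,\nu\rangle\neq0$ for all $\alpha\in\Phi_G$, and let $c$ be the least common multiple of these integers. If $t\in\boldsymbol\mu$ and $\nu(t)$ is isolated in some $L\ne M$, then $t^c=1$. The pull-back to $\boldsymbol\mu$ of a representation violating (R) is therefore invariant under at least $(q-1)/c$ twists. So (R) holds whenever $q-1>c\,|N_G(M)/M|$. For $\mathrm{GL}_n$ we can do much better.

### 5.2. Two inputs from type theory

Let $G=\mathrm{GL}_n(F)$, $M=\prod_{i=1}^r\mathrm{GL}_{n_i}(F)$ and $\sigma=\boxtimes_i\sigma_i$.

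**(I) Supercuspidal unicity** [P, Theorem 8.1]. Up to isomorphism, exactly one representation $\tau_i$ of $\mathrm{GL}_{n_i}(\mathfrak o)$ is typical for the class of $\sigma_i$. It occurs once in $\sigma_i$. It is induced from any maximal simple type in $\sigma_i$ whose group lies in $\mathrm{GL}_{n_i}(\mathfrak o)$.

**(II) Some cover of a maximal simple type in $\sigma$ has a pro-$p$ core.** This is assembled from [MS] as follows.

Let $M'\supset M$ be the Levi subgroup obtained by merging the blocks whose $\sigma_i$ have the same endo-class. Let $(J,\lambda)$ be the semisimple type of [MS, Proposition 2.28]. It has a normal pro-$p$ subgroup $J^1$ with $J=J_MJ^1$, and $\lambda|_{J^1}$ is a multiple of an irreducible representation $\eta$.

By [MS, Propositions 2.30 and 2.31], the pair $(J^1,\eta)$ is decomposed with respect to $M'$, and its intertwining is contained in $JM'J=J^1M'J^1$. It is therefore a $G$-cover of its restriction to $M'$ [BK1, 7.2 and 8.2]. That restriction is a product of pairs, each attached to a single endo-class. Each such pair is a cover of its restriction to the corresponding factors of $M$, by [MS, Lemme 5.19]; in depth zero this is [MP, Proposition 6.7]. By transitivity, $(J^1,\eta)$ is a $G$-cover of its restriction to $M$.

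### 5.3. Proof of Theorem B

*Step 1: normalisation.* Here $A=\boldsymbol\mu^r$, and $A\subset J_M\subset K$. The group $A$ has order prime to $p$ and acts on the $r$ blocks of $F^n$ by distinct characters. So a $K$-stable lattice is the direct sum of its intersections with the blocks. After conjugating by an element of $M$, we may assume that $K=\mathrm{GL}_n(\mathfrak o)$. In the same way, the cover in (II) can be conjugated into this $K$.

By (I), $\tau_M:=\boxtimes_i\tau_i$ is isomorphic to $\operatorname{Ind}_{J_M}^{K_M}\lambda_M$, whichever cover is used.

*Step 2: condition (R) holds.* Suppose that a nonzero representation $Y$ of $A$ violates (R) for some $L\supsetneq M$. The set $\Phi_L$ contains a root $a\mapsto a_i/a_j$ with $i\ne j$, and every element isolated in $L$ satisfies $a_i=a_j$. So $Y$ is isomorphic to its twist by $a\mapsto\epsilon(a_i/a_j)$, for every character $\epsilon$ of $\boldsymbol\mu$.

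Let $(\omega_1,\dots,\omega_r)$ be a weight of $Y$. The elements of $\Omega$ are permutations of one another, so
$$\{\omega_i\epsilon,\ \omega_j\epsilon^{-1}\}=\{\omega_i,\ \omega_j\}$$
as multisets, for every $\epsilon$. Thus every $\epsilon$ equals $1$ or $\omega_j/\omega_i$. This is impossible, since $q-1\geq3$.

*Step 3: multiplicities.* Let $\tau$ be $\mathfrak s$-typical, and put $\pi=i_P^G\sigma$. By §2.1 and the Iwasawa decomposition,
$$m(\tau):=\dim\operatorname{Hom}_K(\tau,\pi)=\dim\operatorname{Hom}_{K_M}(\tau^{K_U},\sigma)>0 .$$

Let $\boxtimes_i\rho_i$ be an irreducible representation of $K_M$ occurring in both $\tau^{K_U}$ and $\sigma$. Suppose $\rho_i$ occurs in an irreducible representation $\sigma_i'$ of $\mathrm{GL}_{n_i}(F)$. Apply Lemma 4.1 to $\sigma$ with the factor $\sigma_i$ replaced by $\sigma_i'$. The multiset of inertial classes of the factors is unchanged, so $\sigma_i'$ is an unramified twist of $\sigma_i$. Thus $\rho_i$ is typical, and $\rho_i\cong\tau_i$ by (I).

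Since $\tau_M$ occurs once in $\sigma$, we conclude that

$$m(\tau)=\dim\operatorname{Hom}_{K_M}(\tau_M,\tau^{K_U})=\dim\operatorname{Hom}_{J_M}(\lambda_M,\tau^{K_U}).\tag{5.1}$$

For the cover in (II), Proposition 5.2 and (5.1) give $\dim\operatorname{Hom}_J(\lambda,\tau)=m(\tau)>0$. Conversely, every constituent of $\operatorname{Ind}_J^K\lambda$ is typical. This proves the theorem for that cover. In particular, there are only finitely many $\mathfrak s$-typical $\tau$.

*Step 4: an arbitrary cover.* For any cover $(J,\lambda)$ as in the theorem, (2.1) and (5.1) give $\dim\operatorname{Hom}_J(\lambda,\tau)\le m(\tau)$ for each typical $\tau$. By §2.2,
$$\sum_{\tau\ \text{typical}}m(\tau)\dim\operatorname{Hom}_J(\lambda,\tau)=\dim\operatorname{Hom}_J(\lambda,\pi)=\dim\operatorname{Hom}_{K_M}(\tau_M,\pi_U).$$
The right side does not depend on the cover, so by Step 3 it equals $\sum m(\tau)^2$. Hence $\dim\operatorname{Hom}_J(\lambda,\tau)=m(\tau)$ for every typical $\tau$. ∎

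**Remark 5.3.** Theorem B also holds for $q=3$ if the central characters of $\sigma_i$ and $\sigma_j$ agree at $-1$ whenever $n_i=n_j$. In that case $\Omega$ is a single character, so Step 2 still gives a contradiction. The other steps need only $q>2$.

**Corollary 5.4.** *For $q>3$, a typical representation of $\mathrm{GL}_n(\mathfrak o)$ is determined by the set of irreducible tempered representations of $\mathrm{GL}_n(F)$ that contain it.*

*Proof.* Schneider and Zink [SZ, §6] index the constituents $\tau_{\mathcal P}$ of $\operatorname{Ind}_J^K\lambda$ by a partially ordered set. For each $\mathcal P$ there is an irreducible tempered representation which contains $\tau_{\mathcal P}$, and which contains $\tau_{\mathcal P'}$ only if $\mathcal P'\le\mathcal P$. So if $\tau_{\mathcal P}$ and $\tau_{\mathcal P'}$ occur in the same tempered representations, then $\mathcal P=\mathcal P'$. By Theorem B, every typical representation is some $\tau_{\mathcal P}$. ∎

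In particular, for $q>3$, the representation of $\mathrm{GL}_n(\mathfrak o)$ that detects a given inertial type with trivial monodromy is unique. Emerton and Gee conjectured this uniqueness for $p>n$ [EG, Conjecture 4.1.3]. If $p>n\ge3$, then $q\geq5$ and the corollary applies. The case $n=2$ is in [H].

## 6. Principal series

Let $G$ be split, $M=T$ and $\mathfrak s=[T,\chi]$. We keep the notation of §4, so $\Omega$ is one $W$-orbit of characters of $A$.

**Lemma 6.1.** *Let $q>5$, let $\alpha$ be a root, and let $\omega'\in\Omega$. Then $\omega'\cdot(\epsilon\circ\alpha)\notin\Omega$ for some character $\epsilon$ of $\boldsymbol\mu$.*

*Proof.* Let $t$ generate $\boldsymbol\mu$. For a character $\psi$ of $A$, put $f(\psi)=\sum_{\beta\in W\alpha}\psi(\beta^\vee(t))$. This function is $W$-invariant, so it is constant on $\Omega$. With $\zeta=\epsilon(t)$,
$$f\big(\omega'\cdot(\epsilon\circ\alpha)\big)=\sum_{\beta\in W\alpha}\omega'(\beta^\vee(t))\,\zeta^{\langle\alpha,\beta^\vee\rangle}.$$
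Each $\beta$ has the same length as $\alpha$. So the exponents lie between $-2$ and $2$, and the exponent $2$ occurs only for $\beta=\alpha$. This Laurent polynomial therefore takes any given value at no more than four $\zeta$. But $\zeta$ takes $q-1>4$ values. ∎

**Proposition 6.2.** *Let $q>5$, let $x\in\overline{C_0}$, and let $\tau$ be an $\mathfrak s$-typical representation of $K=G_x$. Put $H=G_{C_0}^+$. Let $B=TU$ be a Borel subgroup with $K_U\subset H$. Then $e_{H_{\bar U}}$ is injective on $\tau^{K_U}$.*

*Proof.* We have $H=H_{\bar U}H_TH_U$ and $H_U=K_U$. Let $\xi$ be an irreducible constituent of $\tau|_H$ with $\xi^{H_U}\neq0$. It suffices to show that $e_{H_{\bar U}}$ is injective on $\xi^{H_U}$.

Let $A'\subset A$ be the stabiliser of the isomorphism class of $\xi$. Then $\tau^{K_U}$ contains the nonzero $A$-module
$$\bigoplus_{a\in A/A'}a\cdot\tau[\xi]^{K_U}\cong\operatorname{Ind}_{A'}^A\big(\tau[\xi]^{K_U}\big).$$
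If a root $\alpha$ were trivial on $A'$, this module would be invariant under all the twists $\epsilon\circ\alpha$. That would contradict Lemmas 4.1 and 6.1. So no root is trivial on $A'$, and $C_H(A')=H_T$ by (F2).

Replace $H$ by its quotient by a Moy–Prasad subgroup $G_{y,r}\subset\ker\xi$, with $y\in C_0$ and $r$ large. The quotient is a finite $p$-group. It still has an Iwahori decomposition, and $C_H(A')=H_T$ still holds by (F1).

For characters $\theta,\theta'$ of $H_T$, Mackey's formula has a single term and gives
$$\dim\operatorname{Hom}_H\big(\operatorname{Ind}_{H_TH_U}^H\theta,\ \operatorname{Ind}_{H_TH_{\bar U}}^H\theta'\big)=\delta_{\theta,\theta'} .$$
So for $\theta'=\theta$ the two induced representations have exactly one common irreducible constituent $\xi_\theta$. The same formula, with Frobenius reciprocity, shows that
$$\xi_\theta^{H_U}\cong\theta\cong\xi_\theta^{H_{\bar U}} .$$
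Hence the $\xi_\theta$ are pairwise non-isomorphic. They are $A$-stable, by uniqueness.

Glauberman's theorem [I, Theorem 13.1] applies to a solvable group $A'$ acting on a finite group $H$ of coprime order. It says that the $A'$-stable irreducible representations of $H$ are as many as the irreducible representations of $C_H(A')$. So the $\xi_\theta$ exhaust the $A'$-stable irreducible representations, and $\xi\cong\xi_\theta$ for some $\theta$.

Thus $\xi^{H_U}$ is a line $\mathbb Cv$, and $\xi^{H_{\bar U}}\neq0$. By the Iwahori decomposition, the $H_{\bar U}$-translates of $v$ span $\xi$. Therefore $e_{H_{\bar U}}v\neq0$. ∎

### Proof of Theorem C

The listed constituents are typical, because the pairs $(J_{w\chi},\rho_{w\chi})$ are $\mathfrak s$-types.

Conversely, let $\tau$ be $\mathfrak s$-typical. By §2.1, the Bruhat decomposition and Mackey's formula, $\tau$ occurs in $\operatorname{Ind}_{K\cap B}^K\chi'$ for some Borel subgroup $B=TU$ and some $\chi'\in W\chi$.

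The group $K^+K_U$ equals $G_C^+$ for an alcove $C$ of the apartment of $T$ with $x\in\overline C$. The group $N_G(T)\cap K$ permutes these alcoves transitively. After conjugating $(B,\chi')$, we may therefore assume that $K_U\subset H=G_{C_0}^+$.

If $x$ is special, then $G=BK$ for every Borel subgroup $B\supset T$. In that case we may choose $B$ with $K_U\subset H$ at the outset, and take $\chi'=\chi$.

By Frobenius reciprocity, there is a nonzero $v\in\tau^{K_U}$ on which $T_0$ acts by $\chi'$. Put $J=J_{\chi'}$. Since $J\subset I$, we have $J_U\subset K_U$ and $J_{\bar U}\subset H_{\bar U}$. By the Iwahori decomposition of $J$, the projection of $v$ to $\tau[\rho_{\chi'}]$ is $e_{J_{\bar U}}v$. This vector is nonzero, because Proposition 6.2 gives
$$e_{H_{\bar U}}e_{J_{\bar U}}v=e_{H_{\bar U}}v\neq0 .$$
So $\tau$ occurs in $\operatorname{Ind}_{J_{\chi'}}^K\rho_{\chi'}$. ∎
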